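\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S_N}
\newcommand{\mcl}{\mathcal}
\newcommand{\msf}{\mathsf}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\tg}{\widetilde\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm d}

\title{An un-inverted Parisi formula for arbitrary reference measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the free energy of mean-field spin glasses with an arbitrary reference measure on the sphere, for a class of Hamiltonians that contains the mixed $p$-spin models, perceptrons, and the bipartite model. It is the supremum of the sum of an entropy, which depends only on the reference measure, and an energy, which depends only on the Hamiltonian. At zero temperature, this gives a version of Gordon's escape theorem that is asymptotically exact for every set.
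\end{abstract}

\maketitle

\section{Introduction and main results}

Fix $\lambda>0$, a Lipschitz function $u:\R\to\R$, and a nonzero series $\xi(r)=\sum_{p\ge1}\beta_p^2r^p$ that converges on $\R$. For $x,y\in\R^N$, we write $\la x,y\ra:=x\cdot y/N$ and $\|x\|^2:=\la x,x\ra$, and we set $\Sph:=\{x:\|x\|=1\}$. Let $g_1,g_2,\ldots$ be independent centered Gaussian fields on $\R^N$ with covariance $\xi(\la x,y\ra)$. For a probability measure $P$ on $\Sph$, we study the free energy
\begin{equation*}
F_N(P):=\frac1N\E\log\int e^{H_N}\,\d P,\qquad\text{where}\quad H_N(\si):=\sum_{i\le\lambda N}u(g_i(\si)).
\end{equation*}
The choice $u(x)=x$, $\lambda=1$ gives the mixed $p$-spin models. The choice $\xi(r)=r$ gives the perceptron with potential $u$. If moreover $u(x)=\log\cosh(\beta x+h)$, we get the bipartite model with one layer summed out.

For mixed $p$-spin models with independent $\pm1$ spins, the limit of $F_N$ is given by the Parisi formula \cite{Gue,Tal,Pan}, which is an infimum. Mourrat \cite{Mou} asked what becomes in this limit of the Gibbs variational principle, a supremum of energy plus entropy, and rewrote the Parisi formula as a supremum over martingales. We prove a principle of this kind directly, with no assumption on $P$. The measure $P$ can for instance be the Gibbs measure of a lattice Ising model, or the uniform measure on a code or on the solutions of a system of constraints.

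The entropy is defined through a game that involves only linear functions of $\si$. A \emph{profile} is a finite, possibly empty, list $b=(t_k,e_k)_{k\le n}$ with $0\le t_1\le\cdots\le t_n<1$ and $e_k>0$. We also write $b$ for the measure $\sum_ke_k^2\delta_{t_k}$. Let $z_1,\ldots,z_n$ be independent standard Gaussian vectors in $\R^N$. In round $k$, a player who has seen $z_1,\ldots,z_{k-1}$ chooses a center $y_k$ with $\|y_k\|\le1$. The outcome is the \emph{cell}
\begin{equation*}
\mcl C:=\big\{\si\in\Sph\ :\ \|\si-y_k\|^2\le1-t_k\ \text{ and }\ \la\si-y_k,z_k\ra\ge e_k\ \text{ for every }k\big\}.
\end{equation*}
With $\sup\emptyset=-\infty$, the entropy of $b$ is
\begin{equation*}
S_N(P,b):=\sup\big\{c\ :\ \text{some strategy gives }P(\mcl C)\ge e^{Nc}\text{ with probability}\ge\tfrac12\big\}.
\end{equation*}

To define the energy, let $\Gamma$ be the set of continuous, concave, nonincreasing functions $\ga:[0,1]\to[0,\infty)$. Let $(B_t)_{t\in[0,1]}$ be a Brownian motion run so that $\E[B_t^2]=\xi(t)$. For $\ga\in\Gamma$, we set $\ga^\xi(t):=\xi'(t)\ga(t)+\int_t^1\xi''\ga$ and
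\begin{equation}\label{e.V}
V(\ga):=\sup_M\bigg\{\E[u(B_1+M_1)]-\frac12\int_{[0,1]}\frac{\d\,\E[M_t^2]}{\ga^\xi(t)}\bigg\}.
\end{equation}
The supremum is over square-integrable martingales in the filtration of $B$, the measure $\d\,\E[M_t^2]$ includes an atom $M_0^2$ at the origin, and $1/0=\infty$. For a probability measure $\mu$ on $[0,1]$, let $\ga_\mu(t):=\int_t^1\mu[0,s]\,\d s$. Then $V(\ga_\mu)$ is the usual Parisi functional with terminal condition $u$, see Lemma~\ref{l.V}. The energy of $b$ is
\begin{equation*}
\mcl E(b):=\inf_\mu\bigg\{\frac12\int\frac{\d b}{\ga_\mu}+\lambda V(\ga_\mu)\bigg\}.
\end{equation*}
It depends neither on $P$ nor on $N$.

\begin{theorem}[energy--entropy formula]\label{t.main}
As $N\to\infty$, uniformly over all probability measures $P$ on $\Sph$,
\begin{equation*}
F_N(P)=\sup_b\big\{S_N(P,b)+\mcl E(b)\big\}+o(1).
\end{equation*}
\end{theorem}

The single function $S_N(P,\cdot)$ thus determines the free energies of all these models at all temperatures. A supremum is natural in this generality, since the free energy of $(P+P')/2$ is asymptotically the larger of those of $P$ and $P'$. For independent spins, the game reduces to one coordinate.

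\begin{theorem}[independent spins]\label{t.ising}
Let $P_1$ be a probability measure with support $\{-1,1\}$, and let $\phi^*$ be the convex dual of its log-Laplace transform. Then
\begin{equation}\label{e.ising}
\lim_{N\to\infty}F_N(P_1^{\otimes N})=\sup\bigg\{\mcl E\Big(\sum_{k=1}^n\E[\alpha_kz_k]^2\,\delta_{\E[\alpha_{k-1}^2]}\Big)-\E[\phi^*(\alpha_n)]\bigg\}.
\end{equation}
The supremum is over $n$, filtrations $(\mcl F_k)_{0\le k\le n}$, martingales $\alpha$ with values in $[-1,1]$, and adapted real standard Gaussians $z_k$ independent of $\mcl F_{k-1}$.
\end{theorem}

For $u(x)=x$, $\lambda=1$ and $\beta_1=0$, we have $V(\ga)=\frac12\int\xi''\ga$. The functional of \cite{Mou} is then a linearization of the one in \eqref{e.ising}, through the inequality
\begin{equation*}
\frac{e^2}{2\ga_\mu(a)}+\frac12\xi''(t)\ga_\mu(t)\ge\sqrt{\xi''(t)}\,e-\frac12\xi''(t)\mu[0,t](t-a).
\end{equation*}

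At zero temperature, all that matters is whether the cell meets the configuration space. For a nonempty closed set $\Sigma\subseteq\Sph$, let $\mcl B(\Sigma)$ be the set of profiles for which some strategy gives $\mcl C\cap\Sigma\ne\emptyset$ with probability at least $\frac12$.

\begin{theorem}[ground states and sharp escape theorem]\label{t.zero}
As $N\to\infty$, uniformly over $\Sigma$,
\begin{equation}\label{e.zero}
\frac1N\E\max_\Sigma H_N=\sup_{b\in\mcl B(\Sigma)}\,\inf_{\ga\in\Gamma}\bigg\{\frac12\int\frac{\d b}\ga+\lambda V(\ga)\bigg\}+o(1).
\end{equation}
Moreover, if $G$ is a $\lfloor\lambda N\rfloor\times N$ matrix of independent standard Gaussians, then
\begin{equation}\label{e.gordon}
\frac1{N^2}\E\min_{\si\in\Sigma}|G\si|^2=\inf_{b\in\mcl B(\Sigma)}\,\sup_{\ga\in\Gamma}\bigg\{\lambda\int_0^1\frac{\d t}{1+\ga(t)}-\int\frac{\d b}\ga\bigg\}+o(1).
\end{equation}
\end{theorem}

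The largest mass of a profile in $\mcl B(\Sigma)$ is $w^2+o(1)$, where $w:=\E\max_\Sigma\la\si,z_1\ra$ is the Gaussian width. Restricting \eqref{e.gordon} to constant functions $\ga$ therefore gives Gordon's lower bound $(\sqrt\lambda-w)_+^2$ \cite{Gor}. That bound is sharp for convex cones \cite{Sto,ALMT,TOH}, but not in general.

We now discuss earlier work. The formula of \cite{Mou} was extended to convex multi-species models in \cite{CIM}. The limit free energy has since been identified for non-convex multi-species and vector models \cite{CIM2,CM,BM,CHI}, in un-inverted form in \cite{BM}. It has also been identified for the Hopfield model \cite{Hop} and for the Ising and spherical perceptrons \cite{OAI}. The existence of the limit in Theorem~\ref{t.ising} is thus known in the main examples. All these works concern reference measures built from independent spins or from spheres, and we do not use their results. For an arbitrary reference measure, the closest result we know is the TAP upper bound of \cite{Bel} for mixed $p$-spin models, which is designed for high temperature. We know of no earlier formula that is exact for every $P$ or every $\Sigma$. On the other hand, we treat a single overlap only, and we obtain no rate of convergence.

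Several ingredients have precedents. The term $\int\d b/\ga_\mu$ generalizes the entropy in the Crisanti--Sommers formula \cite{CS}, where $b$ is Lebesgue measure. The game resembles the incremental algorithms of \cite{Sub,EMS}, and a constructive lower bound for spherical models was given in \cite{HS}. The representation \eqref{e.V} comes from the stochastic control formula of \cite{AC,JT}, and a version of it appears in \cite{MZ}. We also use planting \cite{ACO}, F\"ollmer's drift \cite{Fol} and stochastic localization \cite{Eld}.

The proof moves the fields $g_i$, a small block at a time, from the term $\lambda V$ into the game, and shows that the optimal value does not change. Let $\ga$ be the minimizer in the energy of an optimal profile. The main observation is that, at overlap $t$, one unit of information can be exchanged for $1/|\ga'(t)|$ units of value, in either direction. To add a block, we correlate it with the outcome of an optimal strategy, and pay for what it reveals about the vectors $z_k$. To remove a block, we hide it in an exponentially long list of independent copies, and are paid for the uncertainty thus created. In both cases, the best balance between energy and information is $V(\ga)$ per field. No cavity computation in the spin variables and no ultrametricity theorem is needed.

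\section{Proofs}

Until the proof of Theorem~\ref{t.main}, we assume that $u$ is bounded. The letter $C$ denotes constants that depend only on $u$, $\xi$ and $\lambda$.

We begin with the Parisi recursion. Given $0\le p_0\le\cdots\le p_n=1$ and $0<\zeta_1\le\cdots\le\zeta_n\le1$, we set $\Phi_n:=u$ and
\begin{gather}
\label{e.rec}
\Phi_{j-1}(x):=\zeta_j^{-1}\log\E\, e^{\zeta_j\Phi_j(x+B_{p_j}-B_{p_{j-1}})},\qquad V_*:=\E[\Phi_0(B_{p_0})],\\
\notag
f_j(h_0,\ldots,h_j):=\sum_{i=1}^j\zeta_i\big(\Phi_i(h_i)-\Phi_{i-1}(h_{i-1})\big).
\end{gather}
Summation by parts gives $|f_j|\le2\|u\|_\infty$. The sequence $\exp f_j(B_{p_0},\ldots,B_{p_j})$ is a martingale started at $1$, and
\begin{equation}\label{e.tele}
u(h_n)=\Phi_0(h_0)+\sum_{j=1}^n\frac{f_j-f_{j-1}}{\zeta_j}.
\end{equation}
In sums of this form, each term with index $j\ge1$ has a nonnegative total coefficient.

\begin{lemma}[properties of $V$]\label{l.V}
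The function $V$ is nondecreasing, and $V(\ga+\ep)\le V(\ga)+C\ep$ for $\ep>0$. On positive $\ga$, it is a convex function of $1/\ga$. If $\mu[0,t]$ equals $0$ on $(0,p_0)$ and $\zeta_j$ on $(p_{j-1},p_j)$, then $V(\ga_\mu)=V_*$. These statements also hold for unbounded Lipschitz $u$.
\end{lemma}

\begin{proof}
The number $\ga^\xi(t)$ is a positive linear functional of $\ga$. This gives monotonicity. It also shows that $1/\ga^\xi(t)$ is a multiple of a weighted harmonic mean of $1/\ga$, hence concave in $1/\ga$, and convexity follows.

We have $(\ga+\ep)^\xi=\ga^\xi+\ep'$ with $\ep':=\xi'(1)\ep$. Split a martingale as $M=M'+M''$, dividing its increments in the ratio $\ga^\xi:\ep'$. Its cost in \eqref{e.V} for $\ga+\ep$ is the cost of $M'$ for $\ga$ plus $\E[(M''_1)^2]/(2\ep')$. As $u$ is Lipschitz, this yields $V(\ga+\ep)\le V(\ga)+C\ep$.

For the identity with $V_*$, we may assume that $u$ is smooth with bounded derivatives. By It\^o's formula, as in \cite{AC,JT},
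\begin{equation*}
V_*=\sup_\theta\E\bigg[u\Big(B_1+\int_0^1\theta_t\,\mu[0,t]\,\d\xi(t)\Big)-\frac12\int_0^1\theta_t^2\,\mu[0,t]\,\d\xi(t)\bigg],
\end{equation*}
where $\theta$ is progressive, and the supremum is attained at a martingale. Here $\ga_\mu^\xi(t)=\int_t^1\mu[0,s]\,\d\xi(s)$. For a martingale $\theta$, integration by parts turns this functional into the one in \eqref{e.V}, with $M_t=\ga_\mu^\xi(0)\theta_0+\int_0^t\ga_\mu^\xi\,\d\theta$. Conversely, every $M$ of finite cost has this form once it is stopped just before time $1$.
\end{proof}

We now fix a sequence $P=P_N$ and a non-principal ultrafilter on the integers, along which all limits in $N$ are taken. Bounded sequences then converge, and countably many tight sequences of random variables converge jointly in law. We write limits in law in sans-serif letters. For processes, we take such limits on a countable dense set of times that contains all the times we name.

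For $\rho\in[0,\lambda]$, let $\omega:=(g_i)_{i\le\rho N}$ and $H^\rho:=\sum_{i\le\rho N}u(g_i)$. In the \emph{game $(c,b)$ at level $\rho$}, the player also sees $\omega$ from the start, and wins if $\int_{\mcl C}e^{H^\rho}\d P\ge e^{Nc}$. Let $Z_k$ be this integral when only the first $k$ pairs of constraints are imposed. The Gaussian tail bound gives
\begin{equation}\label{e.first}
\E[Z_k\mid\omega,z_1,\ldots,z_{k-1}]\le Z_{k-1}\exp\Big(-\frac{Ne_k^2}{2(1-t_k)}\Big).
\end{equation}
Let $\mcl A_\rho$ be the set of limits $(c,b)$ of games $(c_N,b_N)$ that can be won with probability tending to $1$. Here $b$ is a measure on $[0,1]$ and the convergence is weak. A diagonal argument shows that $\mcl A_\rho$ is closed.

\begin{lemma}[zero-one law]\label{l.zeroone}
Suppose that $c_N\to c$ and that the games $(c_N,b_N)$ are won with probability bounded away from $0$. The player may use any filtration in which $\omega$ is known from the start and each $z_k$ is independent of the past. Then $b_N$ converges to a measure $b$ with $b((t,1])\le1-t$ for every $t$ and total mass at most $1$. There are games that do not depend on $N$, are arbitrarily close to $(c,b)$, and can be won with probability tending to $1$. In particular, $(c,b)\in\mcl A_\rho$.
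\end{lemma}

\begin{proof}
\emph{Step 1.} We first merge rounds. For a group of consecutive rounds, let $e^2:=\sum e_k^2$ and $z:=\sum e_kz_k/e$, and let $y$ be the first center of the group, or $0$. The vector $z$ is a standard Gaussian independent of the earlier rounds. Every $\si\in\mcl C$ satisfies
\begin{equation*}
\la\si-y,z\ra\ge e+e^{-1}\sum e_k\la y_k-y,z_k\ra.
\end{equation*}
The last term does not depend on $\si$ and has second moment at most $4/N$. Since $\|z\|\to1$, merging the rounds with $t_k\ge t$ gives $b_N([t,1])\le1-t+o(1)$. Now group the rounds along a fine grid of $[0,1]$ whose interior points are not atoms of $b$, using the center $0$ in the first interval. With probability tending to $1$, the cell $\mcl C$ is then contained in the cell of a fixed profile close to $b$.

\emph{Step 2.} It remains to treat a fixed game. Let $D$ be the infimum of those $r\in[0,1]$ for which the game is won after subtracting $r$ from $c$ and from each $e_k$, with $\inf\emptyset=1$. Set $D_n:=D$ and $D_{k-1}:=\inf_{y_k}\E_{z_k}D_k$. These functions are $N^{-1/2}$-Lipschitz in each $z_j$, and they change by at most $C/N$ when one field $g_i$ is changed. By the Poincar\'e and Efron--Stein inequalities, every strategy has $D\ge\E D_0-o(1)$ in probability, while the strategy that picks minimizers has $D=\E D_0+o(1)$. The hypothesis thus forces $\E D_0\to0$, and the lemma follows.
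\end{proof}

We next regularize the energy. Fix $\eta\in(0,1/2)$, and let $\Gamma_\eta$ be the compact set of $\ga\in\Gamma$ with $\ga(1)=\eta^6$ and slopes in $[-1,-\eta]$. We define
\begin{gather}
\label{e.Xi}
\Xi_\rho(b):=\min_{\ga\in\Gamma_\eta}\bigg\{\frac12\int\frac{\d b}\ga+(\lambda-\rho)V(\ga)+\eta\int_0^1\ga\bigg\},\\
\label{e.U}
U(\rho):=\max_{(c,b)\in\mcl A_\rho}\big\{c+\Xi_\rho(b)\big\}.
\end{gather}
The function $\Xi_\rho$ is weakly continuous, and it does not decrease when mass is added or moved to the right. The maximum in \eqref{e.U} is attained by compactness, and $U$ is Lipschitz since $u$ is bounded. Our aim is to show that $|U'|\le C\eta$.

\begin{lemma}[the minimizer]\label{l.min}
The minimizer $\ga$ in \eqref{e.Xi} is unique. If $b((x,y))=0$, then $\ga$ is affine on $[x,y]$. If $b([0,y))=0$, then $\ga$ has slope $-\eta$ on $[0,y]$.
\end{lemma}

\begin{proof}
The harmonic mean $\ga$ of $\ga_1,\ga_2\in\Gamma_\eta$ is concave, equals $\eta^6$ at $1$, and is at most $\eta^6+1-t$. Its slopes are therefore at least $-1$. Also, $-\ga'=-\frac12\sum_i(\ga/\ga_i)^2\ga_i'\ge\eta$. Hence $\{1/\ga:\ga\in\Gamma_\eta\}$ is convex. By Lemma~\ref{l.V}, the functional is strictly convex in $1/\ga$, which gives uniqueness. In the two other statements, replacing $\ga$ on the interval by the stated affine function lowers $\ga$, keeps it in $\Gamma_\eta$, and leaves $\int\d b/\ga$ unchanged.
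\end{proof}

We will modify strategies in continuous time. A \emph{continuous strategy} at level $\rho$ consists of the following objects.
\begin{itemize}
\item A filtration $(\mcl F_v)_{v\le T}$ with $\omega$ measurable at time $0$, and a Brownian motion $W$ in $\R^N$ for this filtration.
\item A random point $\si$ whose conditional law $Q$ given $\mcl F_T$ has a density with respect to $P$.
\item Countably many progressive processes $y$, called \emph{predictors}.
\end{itemize}
We assume that the variables
\begin{equation*}
\frac1N\Big(H^\rho(\si)-\log\frac{\d Q}{\d P}(\si)\Big),\qquad\la\si,W_v\ra,\qquad\int_0^v\|\si-y_w\|^2\,\d w
\end{equation*}
are tight, and we call their limits $\msf c$, $\msf E(v)$ and $\msf R_y(v)$. With a dot denoting the derivative in $v$, we set $\msf a:=\sup_y(1-\dot{\msf R}_y)_+$.

\begin{lemma}[continuous strategies]\label{l.cont}
Almost surely, $\msf E$ is absolutely continuous with $\msf e:=\dot{\msf E}\in L^2$, and the measure $\msf b:=\int_0^T\msf e(v)^2\delta_{\msf a(v)}\,\d v$ satisfies
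\begin{equation*}
\msf c+\Xi_\rho(\msf b)\le U(\rho).
\end{equation*}
\end{lemma}

\begin{proof}
Fix a point $(c,E,(R_y))$ in the support of the limit law. Let $a^*(v)$ be the essential supremum over $[0,v]$ of the corresponding function $a$, with $a^*(0)=0$. Take $r>0$ and a partition $(v_k)$ of $[0,T]$, and set
\begin{equation*}
z_k:=\pm\frac{W_{v_k}-W_{v_{k-1}}}{\sqrt{v_k-v_{k-1}}},\qquad e_k:=\frac{|E(v_k)-E(v_{k-1})|}{\sqrt{v_k-v_{k-1}}},\qquad t_k:=(a^*(v_{k-1})-r)_+,
\end{equation*}
the sign being that of the increment of $E$. If $t_k>0$, some $R_y$ has average slope less than $1-t_k$ on a subinterval of $[0,v_{k-1}]$. We let $y_k$ be the average of $y$ over this subinterval, projected on the unit ball. If $t_k=0$, we let $y_k:=0$. Let $\mcl C$ be the cell with parameters $(t_k,e_k-r)$, omitting the rounds with $e_k\le r$, and set
\begin{equation*}
\mcl C':=\mcl C\cap\big\{H^\rho-\log(\d Q/\d P)\ge N(c-r)\big\}.
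\end{equation*}
Since $\la y_k,z_k\ra\to0$, the probability $\E[Q(\mcl C')]$ that $\si\in\mcl C'$ is bounded away from $0$. Moreover, $\int_{\mcl C}e^{H^\rho}\d P\ge e^{N(c-r)}Q(\mcl C')$. Applying Lemma~\ref{l.zeroone} and letting $r\to0$, we get
\begin{equation*}
\Big(c,\sum_ke_k^2\delta_{a^*(v_{k-1})}\Big)\in\mcl A_\rho\qquad\text{and}\qquad\sum_ke_k^2\le1.
\end{equation*}
The second statement shows that $E\in H^1$. We conclude by refining the partition and using that $a^*\ge a$ almost everywhere.
\end{proof}

We now fix $\rho$, a maximizer $(c,b)$ in \eqref{e.U}, and the minimizer $\ga$ for $\Xi_\rho(b)$. We set $\zeta:=-\ga'$ and write $b=\bar e^2\int_0^1\delta_{a(v)}\d v$, with $\bar e\ge0$ and $a$ nondecreasing. If $b=0$, we take $a=0$. Constants denoted by $C'$ may depend on these objects and on $\eta$.

We realize $(c,b)$ as a continuous strategy on $[0,1]$. Take games $(c_N,b_N)\to(c,b)$ that are won with probability tending to $1$. Cut $[0,1]$ into intervals with lengths proportional to the $e_k^2$, let $z_k$ be the normalized increment of $W$ over the $k$-th interval, and let $y_v:=y_k$ on this interval. If $b=0$, use the empty profile and $y=0$. Let $Q$ be proportional to $\mathbf 1_{\mcl C}\,e^{H^\rho}P$ if the game is won, and $Q:=P$ otherwise. The Brownian bridges within the intervals are independent of $\si$, and $\int_0^v\la y,\d W\ra\to0$. Hence
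\begin{equation}\label{e.base}
\msf c\ge c,\qquad\msf e\ge\bar e,\qquad\|\si-y_v\|^2\le1-a(v-)+o(1)\ \text{ for every }v>0,
\end{equation}
the last bound holding in probability. We call this the \emph{optimal strategy}, and we mark with a prime the limits attached to a modification of it.

Three remarks will serve to evaluate such modifications. First, let $\tg\in\Gamma_\eta$ and $A:=\bar e/\tg(a)$. Young's inequality gives, at each time $v\le1$,
\begin{equation}\label{e.young}
\frac{\msf e'^2}{2\tg(\msf a')}-\frac{\bar e^2}{2\tg(a)}\ge A(\msf e'-\bar e)+\frac{A^2}2\big(\tg(a)-\tg(\msf a')\big).
\end{equation}

Second, let $\msf L(\tg):=\frac12\int\d(\msf b'-b)/\tg$, for a modification that depends on a small parameter $\delta$. Suppose that $\msf L\ge-C'\delta$ on $\Gamma_\eta$, and that $\msf L(\tg)\ge\msf l-o(\delta)$ as $\delta\to0$ and $\tg\to\ga$, where $\msf l\le C'\delta$. Since $\ga$ is the unique minimizer of a continuous function on a compact set, we then have
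\begin{equation}\label{e.env}
\Xi_{\rho\pm\delta}(\msf b')\ge\Xi_\rho(b)\mp\delta V(\ga)+\msf l-o(\delta).
\end{equation}

Third, let $t\in(0,1)$ be a point of differentiability of $\ga$. The one-sided slopes of $\tg$ at $t$ tend to $-\zeta(t)$ as $\tg\to\ga$. Let $v(t)$ be the Lebesgue measure of $\{a\le t\}$. Let $p$ be any of the following numbers: $a(v(t)-)$ if $v(t)>0$; $a(v(t)+)$ if $v(t)<1$; or $1$ if $v(t)=1$. Then $b$ has no mass strictly between $t$ and $p$. By Lemma~\ref{l.min}, the tangent to $\ga$ at $t$ is also tangent at $p$, so that
\begin{equation}\label{e.tangent}
\ga(p)-\ga(x)\ge\zeta(t)(x-p)\qquad\text{for every }x\in[0,1].
\end{equation}

The next lemma describes what happens when the player receives side information. The correlation with the Brownian motion decreases, but the prediction of $\si$ improves. We denote mutual information by $I(\cdot\,;\cdot)$.

\begin{lemma}[side information]\label{l.side}
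Assume that $b\ne0$, and let $\ep\ge0$. Let $G$ be a random element whose law given $(\omega,W,\si)$ has a density between $e^{-\ep N}$ and $e^{\ep N}$ with respect to a fixed probability measure. Let $\mcl F'_v$ be generated by $\omega$, $G$, $W_{[0,v]}$, and independent auxiliary randomness. There is a continuous strategy at level $\rho$, with this filtration and the same $\si$, for which the following holds almost surely. Further bounded predictors may be added to it.

(1) There are a nondecreasing function $\msf I\ge0$ and a number $\msf I_*\in[\msf I(1),2\ep]$ such that $\Delta:=\msf a'-a\ge0$,
\begin{gather*}
\msf c'\ge c-\msf I_*+\msf I(1),\qquad\msf e'\ge\bar e-(2\Delta\dot{\msf I})^{1/2},\\
\E\,\msf I(v)=\lim N^{-1}I(G;W_{[0,v]}\mid\omega),\qquad\E\,\msf I_*=\lim N^{-1}I(G;W,\si\mid\omega).
\end{gather*}

(2) We have $\int_0^1\Delta\le C'\ep$.

(3) If $0<v<v'\le1$ and $d$ is $\mcl F'_v$-measurable with $\|d\|\le1$, then in the limit both $\la\si-y_v,d\ra^2$ and $\big|\|\si-y_v\|^2-1+a(v-)\big|$ are at most
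\begin{equation*}
a(v'-)-a(v-)+\frac{C'\ep}{v'-v}.
\end{equation*}
\end{lemma}

\begin{proof}
Given $\omega$, conditioning on $G$ multiplies the law of $(W,\si)$ by a density between $e^{-2\ep N}$ and $e^{2\ep N}$. Let $\msf I_*$ be the limit of its logarithm divided by $N$. By martingale representation and Girsanov's theorem, there is an adapted drift $\psi$ such that $W':=W-\int\psi$ is an $\mcl F'$-Brownian motion, and the log-density of $W_{[0,v]}$ is
\begin{equation*}
\int_0^v\psi\cdot\d W'+\frac N2\int_0^v\|\psi\|^2.
\end{equation*}
The stochastic integral has variance $O(N)$. Letting $\msf I(v)$ be the limit of $\frac12\int_0^v\|\psi\|^2$, we obtain the two expectations in (1). The difference $\msf I_*-\msf I(1)$ is the limit of $N^{-1}\log(\d Q'/\d Q)(\si)$. It is nonnegative by Markov's inequality, and it gives the bound on $\msf c'$.

The process $y$ is adapted to both filtrations, so $\int_0^v\la y,\psi\ra=\int_0^v\la y,\d W-\d W'\ra\to0$. Therefore $\int_0^v\la\si-y,\psi\ra$ converges to $\int_0^v\chi$, where $\chi:=\msf e-\msf e'$. We use the predictors $y+s\psi$, $s\in\mathbb Q$. By \eqref{e.base}, they give $\Delta\ge2s\chi-2s^2\dot{\msf I}$. Hence $\Delta\ge0$ and $\chi^2\le2\Delta\dot{\msf I}$, which completes (1).

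For every $\tg$, we have $\tg(a)-\tg(a+\Delta)\ge\eta\Delta$ and $A\ge\bar e/2$. By \eqref{e.young},
\begin{equation}\label{e.crude}
\msf L(\tg)\ge\frac{\eta\bar e^2}{16}\int_0^1\Delta-\frac2\eta\,\msf I(1).
\end{equation}
Lemma~\ref{l.cont} and the optimality of $(c,b)$ give $\msf c'+\Xi_\rho(\msf b')\le c+\Xi_\rho(b)$, and (2) follows.

For (3), we add the predictors equal to $y_v+sd$ after time $v$. By (2), in the limit,
\begin{equation*}
\|\si-y_v\|^2-\la\si-y_v,d\ra^2\ge\inf_s\|\si-y_v-sd\|^2\ge1-a(v'-)-\frac{C'\ep}{v'-v}.
\end{equation*}
It remains to compare this with \eqref{e.base}.
\end{proof}

We can now add and remove fields. Both constructions use a large parameter $K$. We write $X\approx Y$ if $X-Y$ tends to $0$ in probability as $N\to\infty$, then $\delta\to0$, then $K\to\infty$.

\begin{lemma}[adding fields]\label{l.add}
If $\rho<\lambda$, then
\begin{equation*}
\liminf_{\delta\downarrow0}\frac{U(\rho+\delta)-U(\rho)}\delta\ge-C\eta.
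\end{equation*}
\end{lemma}

\begin{proof}
Suppose first that $\zeta\equiv\eta$, which includes the case $b=0$. Then $V(\ga)\le\E[u(B_1)]+C\eta$. Adding independent fields to the optimal strategy increases $\msf c$ by $\delta\,\E[u(B_1)]$, and \eqref{e.env} gives the result. For the other case, we proceed in three steps.

\emph{Step 1.} We plant the new fields. Choose a fine grid $t_0<\cdots<t_{n-1}$ of points of differentiability of $\ga$ in the interval $\{\zeta>\eta\}$. By Lemma~\ref{l.min}, the times $v_j:=v(t_j)$ are positive. For $j<n$, we set
\begin{equation*}
p_j:=a(v_j-),\qquad\zeta_{j+1}:=\zeta(t_j),\qquad s_j:=v_j-K\delta,\qquad x_j:=y_{s_j},
\end{equation*}
and we let $p_n=s_n=1$ and $x_n:=\si$. Since $p_j\le t_j$, Lemma~\ref{l.V} shows that the recursion \eqref{e.rec} has $V_*\ge V(\ga)-C\eta$ when the grid is fine enough.

Let $m\sim\delta N$ be the number of fields to be added. For a field $g$, we abbreviate $f_j(g):=f_j(g(x_0),\ldots,g(x_j))$. Given $(\omega,W,\si)$, let $G=(g'_1,\ldots,g'_m)$ be independent fields, each with density proportional to $e^{f_n(g)}$ with respect to the law of $g_1$. Lemma~\ref{l.side} applies with $\ep=C\delta$.

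\emph{Step 2.} We estimate the information that $G$ carries. Part (3) of Lemma~\ref{l.side}, with $v=s_j$ and $v'=v_j$, gives
\begin{equation}\label{e.orth}
\|\si-x_j\|^2\approx1-p_j\quad\text{and}\quad\la\si-x_j,d\ra\approx0
\end{equation}
for every $\mcl F'_{s_j}$-measurable $d$ with $\|d\|\le1$. It follows that $\la x_i,x_j\ra\approx p_{i\wedge j}$. The covariance of $(g(x_j))_j$ under the reference law is thus close to that of $(B_{p_j})_j$. In particular, the normalizing constant of the density is $\approx1$. Let $D_j:=\E[f_je^{f_j}]$, evaluated at $(B_{p_0},\ldots,B_{p_j})$. By \eqref{e.tele},
\begin{equation}\label{e.reward}
\E[u(g'_1(\si))]\approx V_*+\sum_{j=1}^n\frac{D_j-D_{j-1}}{\zeta_j}.
\end{equation}

Fix $j<n$ and an index $l\le m$, which may depend on $N$. Let $\mcl H$ be generated by $\omega$, $W_{[0,s_j]}$ and $g'_1,\ldots,g'_{l-1}$. Using the auxiliary randomness, draw a copy $(\hat x_i)$ of $(x_i)$ that is conditionally independent given $\mcl H$. This copy is $\mcl F'_{s_j}$-measurable, and $\hat x_i=x_i$ for $i\le j$. For $i,k>j$, \eqref{e.orth} gives
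\begin{equation*}
\la x_i,\hat x_k\ra\approx\la\si,\hat x_k\ra\approx\la x_j,\hat x_k\ra=\la\hat x_j,\hat x_k\ra\approx p_j.
\end{equation*}
The values of $g$ along the two sequences thus have asymptotically the law of two copies of $B$ that agree until time $p_j$ and then evolve independently. The density of $g'_l$ given $\mcl H$ is the conditional average of the normalized $e^{f_n(g)}$. Expand its squared $L^2$ distance to $e^{f_j(g)}$ using the two copies. By the martingale property of $(e^{f_i})$, this distance is $\approx0$. The expected relative entropy of $g'_l$ given $\mcl H$ is therefore $\approx D_j$, uniformly in $l$.

Set $\msf I_j:=\msf I(s_j)$ for $j<n$, and $\msf I_n:=\msf I_*$. Mutual information is at most the expected relative entropy with respect to the reference law. The chain rule therefore gives
\begin{equation}\label{e.info}
(\delta^{-1}\E\,\msf I_j-D_j)_+\approx0\qquad(0\le j\le n),
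\end{equation}
the case $j=n$ being immediate.

Since $D_0=0$, the same bound shows that the expected relative entropy of $G$ given $\omega$, divided by $m$, is $\approx0$. Marton's inequality \cite{Mar} states that a law with relative entropy $D$ with respect to a product of $m$ measures can be coupled with this product so that on average at most $\sqrt{mD/2}$ coordinates differ. We can thus build, from $(\omega,G)$ and the auxiliary randomness, fields $(g''_l)_{l\le m}$ that have exactly the reference law, are independent of $\omega$, and differ from $G$ in a fraction $\approx0$ of the indices. With these fields, the strategy of Lemma~\ref{l.side} becomes a strategy at level $\rho+\delta$.

\emph{Step 3.} We evaluate this strategy. Let $\ell:=\eta$ on $(0,s_0)$ and $\ell:=\zeta_j$ on $(s_{j-1},s_j)$, and let $\mcl W:=\bigcup_j(s_j,v_j)$. For fixed $K$, as $\delta\to0$ and $\tg\to\ga$,
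\begin{equation*}
\tg(a)-\tg(a+\Delta)\ge(\ell-o(1))\Delta-o(1)\mathbf 1_{\mcl W}.
\end{equation*}
Indeed, let $v\in(s_j,s_{j+1})$. If $v>v_j$, then $a(v)>t_j$ and we use the slope of $\tg$ at $t_j$. If $v<v_j$, then $a(v)=p_j+o(1)$ and we use \eqref{e.tangent}. The set $\mcl W$ has measure at most $nK\delta$, and
\begin{equation*}
\tfrac12A^2\ell\Delta-A(2\Delta\dot{\msf I})^{1/2}\ge-\dot{\msf I}/\ell.
\end{equation*}
So \eqref{e.young} yields $\msf L(\tg)\ge-\int_0^1\dot{\msf I}/\ell-o(\delta)$. By \eqref{e.crude}, we may apply \eqref{e.env}. Together with Lemma~\ref{l.cont} and $\zeta_n\le1$, it gives
\begin{equation*}
U(\rho+\delta)-U(\rho)\ge\lim\frac1N\sum_l\E[u(g''_l(\si))]-\frac{\E\,\msf I_0}\eta-\sum_{j=1}^n\frac{\E[\msf I_j-\msf I_{j-1}]}{\zeta_j}-\delta V(\ga)-o(\delta).
\end{equation*}
We divide by $\delta$, let $\delta\to0$ and then $K\to\infty$. By \eqref{e.reward} and \eqref{e.info}, the lower limit is at least $V_*-V(\ga)\ge-C\eta$.
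\end{proof}

\begin{lemma}[removing fields]\label{l.remove}
If $\rho>0$, then
\begin{equation*}
\liminf_{\delta\downarrow0}\frac{U(\rho-\delta)-U(\rho)}\delta\ge-C\eta.
\end{equation*}
\end{lemma}

\begin{proof}
\emph{Step 1.} We hide the last fields in a list. Choose points of differentiability $t_1<\cdots<t_J$ of $\ga$ that cut $[0,1]$ into intervals of length at most $\eta$. Let $v_j:=v(t_j)$, and let $n-1$ be the number of $j$ with $v_j<1$. For $1\le j<n$, we set
\begin{equation*}
p_j:=a(v_j+),\qquad\zeta_j:=\zeta(t_j),\qquad s_j:=v_j+K\delta.
\end{equation*}
We let $p_0=s_0=0$ and $p_n=p_{n+1}=s_n=\zeta_{n+1}=1$. We set $\zeta_n:=\zeta(t_n)$ if $n\le J$ and $\zeta(t_n)<1-\eta$, and $\zeta_n:=1$ otherwise. In both cases, using \eqref{e.tangent} in the first,
\begin{equation}\label{e.top}
\ga(x)\le\eta^6+\zeta_n(1-x)\qquad\text{for every }x\in[0,1].
\end{equation}
We use the recursion \eqref{e.rec} with these $n+1$ steps. Since $p_j\ge t_j$ for $j<n$, Lemma~\ref{l.V} gives $V_*\le V(\ga)+C\eta$.

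Write $\omega=(\omega',G)$, where $G$ consists of the $m\sim\delta N$ fields to be removed. Let $L:=\lceil e^{(4\|u\|_\infty+1)m}\rceil$, let $G_1,\ldots,G_L$ be independent copies of $G$, and let $\iota$ be uniform in $\{1,\ldots,L\}$. We run the optimal strategy with $G=G_\iota$. We then continue $W$ independently up to time $1+\tau$, where $\tau:=\eta^{-3}\delta$, and we set $y_v:=\si$ for $v>1$. Let $\ell:=\zeta_j$ on $(s_{j-1},s_j)$. Let $\kappa:=\ell\bar e/\ga(a)$ on $[0,1]$, and $\kappa:=1$ afterwards. The new player observes
\begin{equation*}
X_v:=W_v+\int_0^v\kappa y.
\end{equation*}
Precisely, $\mcl F'_v$ is generated by $\omega'$, the list $(G_i)$, and $X_{[0,v]}$. We set $\bar y_v:=\E[y_v\mid\mcl F'_v]$ and $d:=y-\bar y$. The innovation process $W':=W+\int\kappa d$ is an $\mcl F'$-Brownian motion. With the same $\si$ and the predictor $\bar y$, this is a continuous strategy at level $\rho-\delta$.

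On $[0,1]$, the process $y$ is piecewise constant and adapted. So for each $i$, the hypothesis $\iota=i$ determines $W$ from $(\omega',G_i,X)$, interval by interval. It thus determines an $\mcl F'$-adapted process $y^{(i)}$, and $y=y^{(\iota)}$.

\emph{Step 2.} We evaluate the new strategy. Define $\Delta$ by letting $\int_0^v\Delta$ be the limit of $\int_0^v\|d\|^2$, and set
\begin{equation*}
\msf I(v):=\frac12\int_0^v\kappa^2\Delta\quad(v\le1),\qquad\msf S:=\frac12\int_1^{1+\tau}\Delta.
\end{equation*}
Let $\pi_v$ be the law of $\iota$ given $\mcl F'_v$. Girsanov's theorem gives, for $v\le1$,
\begin{equation*}
\log(L\pi_v(\iota))=\int_0^v\kappa d\cdot\d W+\frac N2\int_0^v\kappa^2\|d\|^2.
\end{equation*}
Hence $\msf I(1)\le C\delta$ and $\E\,\msf I(v)=\lim N^{-1}I(\iota;\mcl F'_v)$. In particular $\int_0^1\Delta\le C'\delta$, since on $[0,1]$ either $\kappa$ is bounded below, or $b=0$ and $d=0$.

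The same formula, with $\si$ in place of $\iota$, shows that the observations after time $1$ add $N\msf S+o(N)$ to the log-density of $\si$, and that $\E\,\msf S=\lim N^{-1}I(\si;\mcl F'_{1+\tau}\mid\mcl F'_1)$. By Bayes' rule, forgetting $\iota$ at time $1$ subtracts $\log(\pi_*(\iota)/\pi_1(\iota))$ from this log-density, where $\pi_*$ is the law of $\iota$ given $\mcl F'_1$ and $\si$. The last quantity, divided by $N$, is uniformly integrable because $\log L=O(N)$.

Let $\mcl H_j:=\mcl F'_{s_j}$ for $j<n$, let $\mcl H_n:=\mcl F'_{1+\tau}$, and let $\mcl H_{n+1}$ be generated by $\mcl H_n$ and $\si$. We set
\begin{equation*}
I_j:=\lim N^{-1}I(\iota;\mcl H_j),\qquad R:=\lim N^{-1}\E\sum_{g\in G_\iota}u(g(\si)).
\end{equation*}
The observations after time $1$ depend on $\iota$ only through $\si$. We have therefore shown that
\begin{equation}\label{e.cprime}
\E\,\msf c'\ge c-R+I_{n+1}-\E\,\msf I(1)-\E\,\msf S\qquad\text{and}\qquad\E\,\msf S\ge I_n-\E\,\msf I(1).
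\end{equation}

We turn to $\msf b'$. We have $\int_0^v\kappa\la\bar y,d\ra=\int_0^v\la\bar y,\d W'-\d W\ra\to0$. We also have $\int_0^v\la\si-y,d\ra\to0$. Otherwise one of the predictors $y+sd$, which on $[0,1]$ use only auxiliary randomness, would improve the optimal strategy and contradict part (2) of Lemma~\ref{l.side} with $\ep=0$. Writing $\si=(\si-y)+d+\bar y$, we deduce that
\begin{align*}
&\msf e'\ge\bar e+\kappa\Delta\quad\text{and}\quad\msf a'\ge(a-\Delta)_+&&\text{on }[0,1],\\
&\msf e'=\Delta\quad\text{and}\quad\msf a'\ge(1-\Delta)_+&&\text{on }[1,1+\tau].
\end{align*}
In particular, $\msf L\ge-C'\delta$ by \eqref{e.young}. Let $\mcl W:=\bigcup_{j<n}(v_j,s_j)$. As in the previous proof, the slopes at the points $t_j$ and \eqref{e.tangent} give, as $\delta\to0$ and $\tg\to\ga$,
\begin{equation*}
\tg((a-\Delta)_+)-\tg(a)\le(\ell+o(1))\Delta+o(1)\mathbf 1_{\mcl W}\qquad\text{on }[0,1].
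\end{equation*}
Since $A=\kappa/\ell+o(1)$, the right side of \eqref{e.young} integrates to at least $\int_0^1\dot{\msf I}/\ell-o(\delta)$. After time $1$, Young's inequality and \eqref{e.top} give
\begin{equation*}
\frac{\msf e'^2}{2\tg(\msf a')}\ge\frac\Delta{\zeta_n}-\frac{\tg(\msf a')}{2\zeta_n^2}\ge\frac\Delta{2\zeta_n}-\eta^4-o(1).
\end{equation*}
Combining these bounds with \eqref{e.env}, \eqref{e.cprime} and Lemma~\ref{l.cont}, we obtain
\begin{equation}\label{e.gain}
U(\rho-\delta)-U(\rho)\ge\delta V(\ga)-R+Y-\eta\delta-o(\delta),
\end{equation}
where
\begin{equation}\label{e.Y}
Y:=\E\int_0^1\frac{\dot{\msf I}}\ell+\big(I_{n+1}-\E\,\msf I(1)\big)+\Big(\frac1{\zeta_n}-1\Big)\E\,\msf S\ \ge\ \sum_{j=1}^{n+1}\frac{I_j-I_{j-1}}{\zeta_j}.
\end{equation}
The three terms that define $Y$ are nonnegative, and $R-\delta V(\ga)\le2\|u\|_\infty\delta$. If $\zeta_n<1-\eta$ and $\E\,\msf S\ge2\|u\|_\infty\delta/\eta$, then \eqref{e.gain} already gives the desired bound. We may thus assume that
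\begin{equation}\label{e.alt}
\zeta_n=1\qquad\text{or}\qquad\E\,\msf S\le C\eta^2\tau.
\end{equation}

\emph{Step 3.} We build points $x_j$ that depend only on $\mcl H_j$ and on independent randomness. Let $x_0:=0$ and $x_{n+1}:=\si$. For $1\le j<n$, draw $r_j$ uniformly in $(v_j,s_j)$, draw an index $i_j$ from $\pi_{r_j}$, and set $x_j:=y^{(i_j)}_{r_j}$. Then
\begin{equation*}
\lim\E\|x_j-y_{r_j}\|^2=2\lim\E\|d_{r_j}\|^2\le C'/K.
\end{equation*}
By part (3) of Lemma~\ref{l.side} with $\ep=0$, applied at continuity points of $a$, the Gram matrix of $(x_0,\ldots,x_{n-1},\si)$ is $\approx(p_{i\wedge j})_{i,j\le n}$. Finally, let $x_n$ be a conditionally independent copy of $\si$ given $\mcl H_n$. We obtain it by drawing $i_n$ from $\pi_{1+\tau}$, and then sampling under the hypothesis $\iota=i_n$. The vector $(x_0,\ldots,x_n)$ has the same law as $(x_0,\ldots,x_{n-1},\si)$.

We again write $f_j(g):=f_j(g(x_0),\ldots,g(x_j))$, and we let $\Lambda_j$ be the average of $e^{f_j(g)}$ over an independent field $g$. The estimate on the Gram matrix gives $\Lambda_j\approx1$ for $j\le n$. If $\zeta_n=1$, then $f_{n+1}$ does not depend on $x_n$, and $\Lambda_{n+1}\approx1$ as well. Otherwise, \eqref{e.alt} and the monotonicity of $\E\|d_v\|^2$ after time $1$ give $\lim\E\|\si-x_n\|^2\le4\E\,\msf S/\tau\le C\eta^2$. Since $f_{n+1}(g)=f_n(g)+u(g(\si))-u(g(x_n))$, we have in both cases
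\begin{equation}\label{e.Lambda}
\E\log\Lambda_j\approx0\quad(j\le n),\qquad(\E\log\Lambda_{n+1}-C\eta)_+\approx0.
\end{equation}

\emph{Step 4.} We bound $R$. Let $T_i:=\sum_{g\in G_i}f_j(g)$. The Gibbs variational principle on $\{1,\ldots,L\}$, applied to the conditional law of $\iota$, gives
\begin{equation*}
\E[T_\iota]\le I(\iota;\mcl H_j)+\E\log\frac1L\sum_{i=1}^Le^{T_i}.
\end{equation*}
Condition on $\omega'$, $\iota$, $G_\iota$, $W$, $\si$, and the independent randomness of Step~3. For each of the $L^n$ possible tuples $(i_1,\ldots,i_n)$, the points that this tuple would produce depend only on $G_{i_1},\ldots,G_{i_n}$. Given these blocks, the remaining terms $e^{T_i}$ are independent, have mean $\Lambda_j^m$, and lie between $e^{-2\|u\|_\infty m}$ and $e^{2\|u\|_\infty m}$. By Chernoff's bound and the choice of $L$, their average exceeds $2\Lambda_j^m$ with probability at most $\exp(-e^m/4)$. The at most $n+1$ other terms contribute at most $\Lambda_j^m$ to the full average. A union bound over tuples now shows that $L^{-1}\sum_ie^{T_i}\le3\Lambda_j^m$ with probability tending to $1$. Hence
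\begin{equation*}
\lim N^{-1}\E\sum_{g\in G_\iota}f_j(g)\le I_j+\delta\lim\E\log\Lambda_j.
\end{equation*}
We insert this in \eqref{e.tele}, where the last function $f_{n+1}$ has coefficient $1$. With \eqref{e.Y} and \eqref{e.Lambda}, we find
\begin{equation*}
\big(\delta^{-1}(R-Y)-V_*-C\eta\big)_+\approx0.
\end{equation*}
Since $V_*\le V(\ga)+C\eta$, the lemma follows from \eqref{e.gain}.
\end{proof}

It remains to identify $U$ at its two endpoints.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\Theta_N$ denote the supremum in the statement. Since the sequence $P_N$ and the ultrafilter are arbitrary, it suffices to show that $\lim F_N=\lim\Theta_N$. Suppose first that $u$ is bounded. As $U$ is Lipschitz, Lemmas~\ref{l.add} and~\ref{l.remove} give $|U(\lambda)-U(0)|\le C\eta$.

By concentration, $(\lim F_N,0)\in\mcl A_\lambda$, so $U(\lambda)\ge\lim F_N$. By \eqref{e.first}, games at level $\lambda$ that are won with probability tending to $1$ satisfy
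\begin{equation*}
c_N+\frac12\int\frac{\d b_N(t)}{1-t}\le F_N+o(1).
\end{equation*}
Taking $\ga=\eta^6+1-t$ in \eqref{e.Xi}, we get $U(\lambda)\le\lim F_N+C\eta$. Therefore
\begin{equation}\label{e.FU}
|\lim F_N-U(0)|\le C\eta.
\end{equation}

Given $\mu$, the choice $\ga(t)=\eta^6+\int_t^1(\mu[0,s]\vee\eta)\,\d s$ shows that
\begin{equation}\label{e.XiE}
\Xi_0\le\mcl E+C\eta,
\end{equation}
and thus $U(0)\le\lim\Theta_N+C\eta$.

For the converse, note that $\Theta_N$ is bounded by \eqref{e.first}, and let $b_N$ be nearly optimal for it. Write $b_N=b'_N+b''_N$, where $b'_N$ consists of the rounds with $t_k\le1-\eta^2$. By \eqref{e.first} and Markov's inequality, the game $(c'_N,b'_N)$ at level $0$ can be won with probability at least $1/4$, where
\begin{equation*}
c'_N:=S_N(P,b_N)+\frac12\int\frac{\d b''_N(t)}{1-t}-\frac2N.
\end{equation*}
This sequence is bounded, because $b_N$ is nearly optimal and has bounded mass. By Lemma~\ref{l.zeroone}, the limit $(c',b')$ belongs to $\mcl A_0$. Let $\ga$ be the minimizer for $\Xi_0(b')$. Define $\mu$ by $\mu[0,t]=-\ga'(t)$ for $t<1-\eta^2$, and $\mu[0,t]=1$ afterwards. On $[0,1-\eta^2]$, we have $\ga_\mu\ge\max(\ga-\eta^6,\eta^2)$, so $1/\ga_\mu\le1/\ga+\eta^2$. Beyond this interval, $\ga_\mu(t)=1-t$. Also, $V(\ga_\mu)\le V(\ga)+C\eta^2$. Using this $\mu$ in $\mcl E(b_N)$ gives
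\begin{equation*}
\lim\Theta_N\le c'+\Xi_0(b')+C\eta\le U(0)+C\eta.
\end{equation*}
Letting $\eta\to0$ proves the theorem for bounded $u$.

In general, let $u_K(x):=u((-K)\vee x\wedge K)$. Both $F_N/\lambda$ and $V(\ga_\mu)$ are convex functions of the potential $u$, and both lie between $\E[u(B_1)]$ and $\log\E[e^{u(B_1)}]$. For $r\in(0,1)$, write
\begin{equation*}
u=(1-r)u_K+r\big(u_K+(u-u_K)/r\big),
\end{equation*}
and do the same with $u$ and $u_K$ exchanged. For $K$ large, this shows that replacing $u$ by $u_K$ changes both functions by at most $Cr$, uniformly in $P$, $\mu$ and large $N$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.ising}]
By the preceding truncation, we may assume that $u$ is bounded. Given $(\alpha,z)$, we may assume that $e_k:=\E[\alpha_kz_k]\ge0$, and we set $t_k:=\E[\alpha_{k-1}^2]$. Run independent copies in the $N$ coordinates, take $y_k:=\alpha_{k-1}$, and let $Q$ be the product measure with mean $\alpha_n$. By the law of large numbers,
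\begin{equation*}
\|\si-y_k\|^2\to1-t_k,\qquad\la\si-y_k,z_k\ra\to e_k,\qquad\frac1N\log\frac{\d Q}{\d P}(\si)\to\E[\phi^*(\alpha_n)].
\end{equation*}
As in the proof of Lemma~\ref{l.cont}, the profile with slightly smaller parameters has entropy at least $-\E[\phi^*(\alpha_n)]-o(1)$. Its energy is close to that of $\sum_ke_k^2\delta_{t_k}$, because concavity gives $\ga_\mu(t')\le\ga_\mu(t)(1-t')/(1-t)$ for $t'\le t<1$. Theorem~\ref{t.main} then yields the lower bound.

Conversely, take a fixed game $(c,b)$ at level $0$ that is won with probability tending to $1$. Sample $\si$ from $P(\cdot\mid\mcl C)$ if the game is won, and from $P$ otherwise. Let $i$ be a uniformly random coordinate, and set $\alpha_k:=\E[\si_i\mid i,z_1,\ldots,z_k]$. Then
\begin{equation*}
1-\E[\alpha_{k-1}^2]\le\E\|\si-y_k\|^2\le1-t_k+o(1),\qquad\E[\alpha_kz_{k,i}]\ge e_k-o(1).
\end{equation*}
Since relative entropy with respect to a product measure is superadditive, we also have $\E[\phi^*(\alpha_n)]\le-c$. By Lemma~\ref{l.zeroone} and \eqref{e.XiE}, the right side of \eqref{e.ising} is at least $U(0)-C\eta$. We conclude with \eqref{e.FU}.
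\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.zero}]
\emph{Step 1.} Let $\mcl E_\infty(b)$ be the infimum in \eqref{e.zero}, and let $\mcl E_\beta$ be the energy for the potential $\beta u$. By \eqref{e.V}, the quantity $\mcl E_\beta/\beta$ is this same infimum restricted to functions of the form $\beta\ga_\mu$. For positive $\ga\in\Gamma$, the function $\ga\wedge\beta(1-t)$ has this form. Hence
\begin{equation*}
\mcl E_\infty(b)\le\frac{\mcl E_\beta(b)}\beta\le\mcl E_\infty(b)+\frac1{2\beta}\int\frac{\d b(t)}{1-t}.
\end{equation*}
Suppose that $|\Sigma|\le e^{DN}$ for a fixed $D$, and let $P$ be uniform on $\Sigma$. Then $S_N(P,\cdot)$ takes values in $[-D,0]$ on $\mcl B(\Sigma)$, and equals $-\infty$ elsewhere. By \eqref{e.first}, the last integral is at most $2D+o(1)$ on $\mcl B(\Sigma)$. Applying Theorem~\ref{t.main} and letting $\beta\to\infty$ proves \eqref{e.zero} for such sets.

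\emph{Step 2.} A general $\Sigma$ contains an $r$-net $\Sigma_r$ with at most $(3/r)^N$ points. The increment $H_N(\si)-H_N(\si')$ is centered and sub-Gaussian with variance proxy $CN\|\si-\si'\|^2$. By Dudley's bound, passing to the net changes the left side of \eqref{e.zero} by at most $Cr\sqrt{\log(3/r)}$.

On the right side, $\mcl B(\Sigma_r)\subseteq\mcl B(\Sigma)$. Conversely, let $b_N\in\mcl B(\Sigma)$ have limit $b$. By Step~1 of Lemma~\ref{l.zeroone}, we have $b(\{1\})=0$, and the cell of a fixed profile close to $b$ meets $\Sigma$ with probability bounded below. After lowering its parameters by $O(r)$, it meets $\Sigma_r$. By Lemma~\ref{l.zeroone}, for $r$ small and $N$ large, $\mcl B(\Sigma_r)$ thus contains a profile as close to $b$ as we wish.

It remains to see that $\mcl E_\infty$ is continuous at $b$. Restricting the infimum to $\ga\ge\ep$ costs at most $C\ep$. The functions $1/\ga$ are then bounded by $1/\ep$, and by concavity their derivatives are bounded by $1/(\ep(1-t))$. Since $b(\{1\})=0$, continuity follows, and so does \eqref{e.zero}.

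\emph{Step 3.} To prove \eqref{e.gordon}, we apply \eqref{e.zero} with $\xi(r)=r$ and
\begin{equation*}
u_K(x):=\min_{|\theta|\le K}(\theta x+\theta^2/2),
\end{equation*}
and we let $K\to\infty$. The function $u_K$ is Lipschitz, lies between $-x^2/2$ and $0$, and equals $-x^2/2$ on $[-K,K]$.

For a set $I$ of rows, let $q(I):=\min_\Sigma\sum_{i\notin I}g_i(\si)^2$, so that the left side of \eqref{e.gordon} is $\E[q(\emptyset)]/N$. With high probability, the maximizer for $u_K$ has $|g_i(\si)|>K$ for at most $CN/K^2$ rows. In this case,
\begin{equation*}
\min_{|I|\le CN/K^2}q(I)\le-2\max_\Sigma\sum_iu_K(g_i(\si))\le q(\emptyset).
\end{equation*}
We have $\E[q(I)]\ge\E[q(\emptyset)]-|I|$, and $\sqrt{q(I)}$ is a $1$-Lipschitz function of $G$. By Gaussian concentration and a union bound, the two ends of the display differ by $o_K(1)N$.

On the right side of \eqref{e.zero}, the choice $\d M=-\ga(1+\ga)^{-1}\d B$ gives $V(\ga)\ge-\frac12\int(1+\ga)^{-1}$. For every martingale $\theta$ bounded by $K$, the definition of $u_K$ and the Kunita--Watanabe inequality give
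\begin{equation*}
V(\ga)\le\E[\theta_1B_1+\theta_1^2/2]+\frac12\int_{[0,1]}\ga(t)\,\d\,\E[\theta_t^2].
\end{equation*}
For $\theta=-\int(1+\ga)^{-1}\d B$, this expression equals $-\frac12\int(1+\ga)^{-1}$. Truncating $\theta_1$ at $\pm K$ changes it by $o_K(1)$, uniformly over $\ga\le D$. Finally, replacing $\ga$ by $\ga\wedge D$ costs at most $C/D$ in both variational problems. Letting $K\to\infty$ and then $D\to\infty$ yields \eqref{e.gordon}.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{ACO} D.~Achlioptas and A.~Coja-Oghlan. Algorithmic barriers from phase transitions. \emph{FOCS}, 2008.

\bibitem{Hop} A.~Ali, J.~Boursier, H.-B.~Chen, F.-H.~Ho, V.~Issa, and J.-C.~Mourrat. Free energy of the Hopfield model. arXiv:2611.03306.

\bibitem{ALMT} D.~Amelunxen, M.~Lotz, M.~B.~McCoy, and J.~A.~Tropp. Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference} 3, 2014.

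\bibitem{AC} A.~Auffinger and W.-K.~Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335, 2015.

\bibitem{Bel} D.~Belius. High temperature TAP upper bound for the free energy of mean field spin glasses. Preprint, 2022.

\bibitem{BM} J.~Boursier and J.-C.~Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350.

\bibitem{CHI} H.-B.~Chen, F.-H.~Ho, and V.~Issa. Free energy of non-convex vector spin glasses. arXiv:2610.18744.

\bibitem{CIM} H.-B.~Chen, V.~Issa, and J.-C.~Mourrat. The convex structure of the Parisi formula for multi-species spin glasses. arXiv:2508.06397.

\bibitem{CIM2} H.-B.~Chen, V.~Issa, and J.-C.~Mourrat. Free energy of non-convex multi-species spin glasses with centered Ising spins. arXiv:2606.16636.

\bibitem{CM} H.-B.~Chen and J.-C.~Mourrat. Free energy of non-convex multi-species spherical spin glasses. arXiv:2609.32710.

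\bibitem{CS} A.~Crisanti and H.-J.~Sommers. The spherical $p$-spin interaction spin glass model: the statics. \emph{Z. Phys. B} 87, 1992.

\bibitem{EMS} A.~El~Alaoui, A.~Montanari, and M.~Sellke. Optimization of mean-field spin glasses. \emph{Ann. Probab.} 49, 2021.

\bibitem{Eld} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem{Fol} H.~F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Springer, 1985.

\bibitem{Gor} Y.~Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1317, 1988.

\bibitem{Gue} F.~Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233, 2003.

\bibitem{HS} B.~Huang and M.~Sellke. A constructive proof of the spherical Parisi formula. arXiv:2311.15495.

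\bibitem{JT} A.~Jagannath and I.~Tobasco. A dynamic programming approach to the Parisi functional. \emph{Proc. Amer. Math. Soc.} 144, 2016.

\bibitem{Mar} K.~Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory} 32, 1986.

\bibitem{MZ} A.~Montanari and K.~Zhou. Which exceptional low-dimensional projections of a Gaussian point cloud can be found in polynomial time? Preprint, 2024.

\bibitem{Mou} J.-C.~Mourrat. Un-inverting the Parisi formula. arXiv preprint, 2023.

\bibitem{OAI} OpenAI. The free energy of the Ising random perceptron; The free energy of the spherical random perceptron. Preprints, github.com/openai/math, 2026.

\bibitem{Pan} D.~Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem{Sto} M.~Stojnic. Regularly random duality. Preprint, 2013.

\bibitem{Sub} E.~Subag. Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.} 74, 2021.

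\bibitem{Tal} M.~Talagrand. The Parisi formula. \emph{Ann. of Math.} 163, 2006.

\bibitem{TOH} C.~Thrampoulidis, S.~Oymak, and B.~Hassibi. Regularized linear regression: a precise analysis of the estimation error. \emph{COLT}, 2015.

\end{thebibliography}

\end{document}
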